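\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\ball}{\overline{\mathbb{B}}{}^3}
\newcommand{\og}{\overline{g}}
\newcommand{\oR}{\overline{\mathrm{R}}}
\newcommand{\on}{\overline{\nabla}}
\newcommand{\sect}{\overline{\mathrm{sect}}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Exp}{\mathrm{Exp}}
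\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\be}{\mathbf{e}}

\title[Minimal disks in nonpositive curvature]{Stability and uniqueness of minimal disks in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nitsche's theorem says that a smooth Jordan curve of total curvature at most $4\pi$ in $\R^3$ spans exactly one minimal disk, and that this disk is strictly stable. We show that it holds in every Cartan--Hadamard manifold, of any dimension, and in every complete, simply connected, nonpositively curved manifold with two-convex boundary. This removes both the pinching condition and the bound on the derivative of the Ricci tensor from a theorem of Alvarez, Lefeuvre, Lowe and Smith. The main step is that, in nonpositive curvature and in any codimension, a minimal disk of total Gaussian curvature at most $2\pi$ is stable. In $\R^n$, $n\geq4$, this improves the constant $4\pi/3$ of Barbosa and do Carmo. The constants $4\pi$ and $2\pi$ are sharp.
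\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
This paper is about curves which span only one minimal disk. The model result is due to Nitsche \cite{Nit73} (see \cite{LJ94} for curves which are not analytic): \emph{a smooth Jordan curve of total curvature at most $4\pi$ in $\R^3$ spans exactly one minimal disk, and this disk is immersed and strictly stable.} The proof has two parts. By the Gauss--Bonnet formula, every minimal disk spanning the curve has total Gaussian curvature at most $2\pi$, and this forces stability (see also \cite{BdC76}). A mountain pass argument then rules out a second solution.

Barbosa--do Carmo \cite{BdC80} extended the first part to $3$-dimensional space forms, and Li-Jost \cite{LJ94} proved uniqueness in $\mathbb{H}^3$. In variable curvature, Alvarez--Lefeuvre--Lowe--Smith \cite{ALLS26a} recently treated Riemannian $3$-balls with mean convex boundary such that, for some $\kappa>0$,
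\begin{equation}\label{eq:ALLS}
-(1+\alpha_\star)\kappa^2\leq\sect\leq-\kappa^2\qquad\text{and}\qquad\|\on\,\overline{\mathrm{Ric}}\|\leq\alpha_\star\kappa^3\ ,
\end{equation}
where $\alpha_\star=(4\sqrt{17}-8)/13\approx0.653$. For curves of total curvature at most $4\pi$ on the boundary sphere, they obtained strict stability, and uniqueness among embedded disks.

In higher codimension, the known constants are smaller even in Euclidean space. Barbosa--do Carmo \cite{BdC80} proved that minimal disks in $\R^n$ of total Gaussian curvature less than $4\pi/3$ are stable, and Sauvigny \cite{Sau85} obtained uniqueness for a class of polygons of total curvature less than $10\pi/3$. Uniqueness of the disk in $\R^n$ under the bound $4\pi$ is part of the statement of a conjecture of Ekholm--White--Wienholtz \cite[\S5]{EWW02}.

The stability results of \cite{BdC80,ALLS26a} rest on a pointwise curvature bound for a conformal metric on the disk. Such a bound involves two derivatives of the second fundamental form, which is how $\on\,\overline{\mathrm{Ric}}$ enters \eqref{eq:ALLS}. We use instead a holonomy estimate, in which the ambient curvature is never differentiated. It gives Nitsche's constant in all dimensions, assuming only that this curvature is nonpositive.

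\subsection{Main results}
Let $(M,\og)$ be a smooth, connected Riemannian manifold of dimension $n\geq3$, possibly with boundary, with sectional curvature $\sect$. We call $\partial M$ \emph{two-convex} if the sum of its two smallest principal curvatures is nonnegative, the sign being such that Euclidean balls are two-convex. For $n=3$, this means that $\partial M$ is (weakly) \emph{mean convex}. The \emph{total curvature} of a smooth closed curve $c$ with unit tangent $T$ is
\begin{equation*}
K_c:=\int_c|\on_TT|\,\dd\ell\ .
\end{equation*}
Branched minimal disks and stability are defined in Section \ref{s:prelim}.

\begin{theoremABC}\label{thm:A}
Suppose that $(M,\og)$ is complete and simply connected, that $\sect\leq0$, and that $\partial M$ is empty or two-convex. Then every smooth Jordan curve $c$ in $M$ with
\begin{equation*}
K_c\leq4\pi
\end{equation*}
bounds exactly one branched minimal disk. This disk has no interior or boundary branch points, and it is strictly stable.
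\end{theoremABC}

\begin{remark}
If $\partial M$ is empty, the disk is embedded. Indeed, Choe--Gulliver \cite{CG03}, extending \cite{EWW02}, showed that in a Cartan--Hadamard manifold every branched minimal surface bounded by a smooth Jordan curve with $K_c\leq4\pi$ is embedded. For $M=\R^n$, Theorem \ref{thm:A} proves the assertion about disks in the conjecture of \cite{EWW02}. It says nothing about the rest of that conjecture, which concerns other topological types.
\end{remark}

In the setting of \cite{ALLS26a}, the conditions \eqref{eq:ALLS} thus reduce to $\sect\leq0$, and uniqueness holds in a larger class of surfaces.

\begin{corollary}\label{cor:ball}
Suppose that $(\ball,\og)$ has mean convex boundary and that $\sect\leq0$. Let $c$ be a smooth Jordan curve in $\mathbb{S}^2=\partial\ball$ with $K_c\leq4\pi$. Then $c$ bounds exactly one branched minimal disk, which is embedded and strictly stable. It bounds no other compact, connected, embedded minimal surface, of any topological type.
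\end{corollary}

Theorem \ref{thm:A} rests on the following criterion, in which no global hypothesis is made on $M$.

\begin{theoremABC}\label{thm:B}
Let $D$ be a compact, immersed minimal disk, with Gaussian curvature $\sigma$, in a Riemannian manifold of any dimension with $\sect\leq0$.
\begin{enumerate}
\item If $\int_D|\sigma|\leq2\pi$, then $D$ is stable.
\item If $\int_D|\sigma|<2\pi$, or if $K_{\partial D}\leq4\pi$, then $D$ is strictly stable.
\end{enumerate}
\end{theoremABC}

Neither constant can be increased, even for embedded disks under the hypotheses \eqref{eq:ALLS}.

\begin{theoremABC}\label{thm:C}
For every $\epsilon>0$ there exist a smooth, compact, strictly convex domain in $\mathbb{H}^3$ and a smooth Jordan curve $c$ on its boundary, with $K_c<4\pi+\epsilon$, which bounds two distinct embedded minimal disks in this domain. One of them is unstable and satisfies $\int|\sigma|<2\pi+\epsilon$. The same is true in $\R^3$.
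\end{theoremABC}

\begin{remark}
Sharpness of $4\pi$ in $\R^3$ was shown in \cite{EWW02} by means of a branched disk, while the embedded examples of \cite{ALLS26a} have total curvature about $4.25\pi$. Our examples are pieces of helicoids, and we claim no priority for this elementary construction.
\end{remark}

\begin{remark}
The hypothesis $\sect\leq0$ cannot be replaced by $\sect\leq\epsilon$ for any $\epsilon>0$. Give $\ball$ a smooth metric $\dd r^2+f(r)^2g_{\mathbb{S}^2}$, $0\leq r\leq R$, with $f(R)=f'(R)=1$ and $\int_0^Rf>1$. The boundary is convex and its equator has total curvature $2\pi$. The totally geodesic equatorial disk has larger area than a boundary hemisphere, so it differs from the least area disk. Rescaling makes $|\sect|$ as small as we wish.
\end{remark}

\subsection{Area simple metrics}
In \cite{ALLS26b}, a metric on $\ball$ with mean convex boundary is called \emph{area simple} if each round circle of $\mathbb{S}^2$ spans a unique minimal disk, which is embedded and strictly stable. These are the metrics for which the boundary area rigidity problem is studied there. By Corollary \ref{cor:ball}, a nonpositively curved metric with mean convex boundary is area simple as soon as all round circles have total curvature at most $4\pi$.

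\subsection{Negative curvature}
When $\sect\leq-\kappa^2$, the embeddedness theorem of \cite{CG03} allows $K_c$ to exceed $4\pi$ by an area term. We have not been able to prove the corresponding refinement of Theorem \ref{thm:B}.

\begin{question}
If $\sect\leq-\kappa^2$, is every immersed minimal disk $D$ satisfying $\int_D|\sigma|\leq2\pi+\kappa^2\Area(D)$ stable?
\end{question}

\section{Geometric preliminaries}\label{s:prelim}

\subsection{Curvature}
We write $\on$ for the Levi-Civita connection of $\og$, and we set $\oR(X,Y):=[\on_X,\on_Y]-\on_{[X,Y]}$ and $\oR(X,Y,Z,W):=\langle\oR(X,Y)Z,W\rangle$. Thus $\sect(X,Y)=\oR(X,Y,Y,X)$ for orthonormal $X,Y$. From now on, $\sect\leq0$. The symmetric form $\oR(\cdot,Z,Z,\cdot)$ is then negative semidefinite, so that
\begin{equation}\label{eq:CS}
\oR(X,Z,Z,Y)^2\leq\oR(X,Z,Z,X)\,\oR(Y,Z,Z,Y)\ .
\end{equation}

\subsection{Minimal disks and stability}
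Let $D$ be a compact, oriented, immersed minimal disk, smooth up to the boundary. Let $g$ be its induced metric, $\nabla$ and $\nabla^\perp$ its tangent and normal connections, and $A(X,Y):=(\on_XY)^\perp$ its second fundamental form. We fix a positive orthonormal frame $(e_1,e_2)$ of $TD$. Area and length elements will be omitted from integrals. By Gauss' equation,
\begin{equation}\label{eq:Gauss}
\sigma=\sect(e_1,e_2)-\tfrac12\|A\|^2\leq0\ .
\end{equation}
If $k_D$ is the geodesic curvature of $\partial D$, then
\begin{equation}\label{eq:GB}
2\pi+\int_D|\sigma|=\int_{\partial D}k_D\qquad\text{and}\qquad K_{\partial D}=\int_{\partial D}\sqrt{k_D^2+|A(T,T)|^2}\ .
\end{equation}

For a normal field $V$ and a domain $\Omega\subseteq D$, we set
\begin{equation*}
I_\Omega(V):=\int_\Omega\Big(|\nabla^\perp V|^2-\|\langle A,V\rangle\|^2-\sum_i\oR(e_i,V,V,e_i)\Big)\ .
\end{equation*}
When $V$ vanishes on $\partial D$, $I_D(V)=\int_D\langle V,JV\rangle$ is the second variation of area, and $J$ is the \emph{Jacobi operator}. We call $D$ \emph{stable} if the least Dirichlet eigenvalue $\lambda_0(J)$ is nonnegative, and \emph{strictly stable} if it is positive.

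\subsection{The connection defined by a unit normal field}\label{ss:nu}
Let $\nu$ be a smooth unit normal field on $D$, and let $S$ be its shape operator, so that $\langle SX,Y\rangle=-\langle A(X,Y),\nu\rangle$. Define
\begin{equation*}
q:=\frac{\|S\|}{\sqrt2}\ ,\qquad a:=|\sigma|-q^2\ ,\qquad b:=|\nabla^\perp\nu|^2-\sum_i\sect(e_i,\nu)\ .
\end{equation*}
As $S$ is symmetric and trace-free, $|SX|=q|X|$ for all $X$. For every function $u$,
\begin{equation}\label{eq:index}
I_\Omega(u\nu)=\int_\Omega\big(|\nabla u|^2+(b-2q^2)u^2\big)\ .
\end{equation}
Projecting $\on$ orthogonally gives a metric connection $\hat\nabla$ on the rank $3$ bundle $TD\oplus\R\nu$. Let $\hat R$ be its curvature, and let $F$ be the operator norm of $\hat R(e_1,e_2)$. The next lemma is all that we need to know about the ambient manifold. Its conclusion is the same in every codimension.

\begin{lemma}\label{lem:F}
We have $a\geq0$, $b\geq0$ and $F^2\leq a(a+b)$. In particular, for all real $\tau$,
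\begin{equation}\label{eq:F}
2\tau F\leq(1+\tau^2)a+b\ .
\end{equation}
\end{lemma}

\begin{proof}
We have $\langle\hat R(e_1,e_2)e_2,e_1\rangle=\sigma-\det S=-a$ and
\begin{equation*}
\hat R(e_1,e_2)\nu=(\nabla_{e_1}S)e_2-(\nabla_{e_2}S)e_1=:f\ .
\end{equation*}
Hence $F^2=a^2+|f|^2$. Let $\xi$ and $\eta$ be the components orthogonal to $\nu$ of $A(e_1,e_1)$ and $A(e_1,e_2)$, and let $\nu_i:=\nabla^\perp_{e_i}\nu$. By \eqref{eq:Gauss}, $a=a_0+a_1$ and $b=b_0+b_1$, where the four functions
\begin{equation*}
a_0:=-\sect(e_1,e_2)\ ,\quad a_1:=|\xi|^2+|\eta|^2\ ,\quad b_0:=-\sum_i\sect(e_i,\nu)\ ,\quad b_1:=|\nu_1|^2+|\nu_2|^2
\end{equation*}
are nonnegative. By the Codazzi equation, $f=f_0+f_1$, where $f_0$ is the tangential part of $\oR(e_1,e_2)\nu$ and
\begin{equation*}
f_1=\big(\langle\xi,\nu_2\rangle-\langle\eta,\nu_1\rangle\big)e_1+\big(\langle\xi,\nu_1\rangle+\langle\eta,\nu_2\rangle\big)e_2\ .
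\end{equation*}
By \eqref{eq:CS}, $|f_0|^2=\oR(e_2,e_1,e_1,\nu)^2+\oR(e_1,e_2,e_2,\nu)^2\leq a_0b_0$. The components of $f_1$ are the inner products of $(\nu_1,\nu_2)$ with $(-\eta,\xi)$ and $(\xi,\eta)$. These two vectors are orthogonal and have squared length $a_1$, so $|f_1|^2\leq a_1b_1$. Therefore
\begin{equation*}
|f|\leq\sqrt{a_0b_0}+\sqrt{a_1b_1}\leq\sqrt{ab}\ .
\end{equation*}
Finally, $2\tau\sqrt{a(a+b)}\leq\tau^2a+(a+b)$, which gives \eqref{eq:F}.
\end{proof}

\subsection{Branched minimal disks}
Let $\D$ be the open unit disk, and let $E(u):=\frac12\int_\D|\dd u|^2$ denote the energy. We regard $M$ as a subset of a manifold $\hat M$ without boundary, of the same dimension. A \emph{branched minimal disk} bounded by $c$ is a continuous map $u:\cD\to M$ of finite energy which is smooth, harmonic and weakly conformal in $\D$, and whose restriction to $\partial\D$ is a weakly monotone parametrization of $c$. We identify maps which differ by a conformal or anticonformal automorphism of $\D$.

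We use the following classical facts (see \cite{HH70} and \cite[Chapter 2]{DHT10}). If $c$ is smooth, then $u$ is smooth on $\cD$ and has finitely many branch points. Near each such point $z_0$, $u_z=(z-z_0)^j(\mathbf{a}+o(1))$ with $\mathbf{a}\neq0$, and the order $j$ is even if $z_0\in\partial\D$. The Gauss--Bonnet formula reads
\begin{equation}\label{eq:GBbranched}
2\pi+\int|\sigma|+2\pi\sum_{z_0\in\D}j+\pi\sum_{z_0\in\partial\D}j=\int k_D\leq K_c\ .
\end{equation}

\section{Holonomy and intrinsic estimates on minimal disks}

Throughout this section, $D$ is an immersed minimal disk with $\int_D|\sigma|\leq2\pi$, and $\nu$ is a smooth unit normal field on $D$. A \emph{subdisk} is either $D$ itself, or the closed region enclosed by a smooth Jordan curve in the interior of $D$. Subdisks of the second kind are called \emph{interior}.

We will bound \eqref{eq:index} from below by integrating over the level curves of $u$, as in the symmetrization behind \cite{BdC76,BdC80}. In $\R^3$, that argument uses the isoperimetric inequality for the Gauss image. Here this inequality is only valid up to a defect, which is measured by the holonomy of $\hat\nabla$.

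\subsection{Holonomy}
Identify $\mathfrak{so}(3)$ with $\R^3$ through the vector product, and let $\bk:=(0,0,1)$. In the frame $(e_1,e_2,\nu)$,
\begin{equation*}
\hat\nabla=\dd+\alpha\ ,\qquad\alpha(X)=\omega(X)\bk+\bk\times SX\ ,
\end{equation*}
where $\omega(X):=\langle\nabla_Xe_1,e_2\rangle$ satisfies $\dd\omega=|\sigma|\,\dd\Area_g$.

Give $\mathrm{Spin}(3)$ the bi-invariant metric defined by the norm of $\R^3$. It is a round sphere, in which $1$ and $-1=\exp(2\pi\bk)$ are antipodal points at distance $2\pi$. Given a subdisk $\Omega$, parametrize $\partial\Omega$ positively by arc length $s\in[0,\ell]$, and let $h:[0,\ell]\to\mathrm{Spin}(3)$ solve $h'h^{-1}=-\alpha(T)$ with $h(0)=1$. We set
\begin{equation*}
\theta(\Omega):=\dist(1,h(\ell))\in[0,2\pi]\ ,\qquad m(\Omega):=\int_\Omega|\sigma|\in[0,2\pi]\ ,\qquad L(\Omega):=\int_{\partial\Omega}q\ .
\end{equation*}
By bi-invariance, $\theta(\Omega)$ is independent of the base point. Note that it depends on $\nu$ only through the values of $\nu$ along $\partial\Omega$.

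\begin{lemma}\label{lem:Stokes}
Let $\Omega_1,\dots,\Omega_k$, $k\geq0$, be disjoint subdisks in the interior of a subdisk $\Omega$, and let $\Sigma:=\Omega\setminus\bigcup_i\Omega_i$. Then
\begin{equation*}
\theta(\Omega)\leq\sum_i\theta(\Omega_i)+\int_\Sigma F\ .
\end{equation*}
If $k=1$, then also $\theta(\Omega_1)\leq\theta(\Omega)+\int_\Sigma F$.
\end{lemma}

\begin{proof}
Let $\gamma_t(s)$, $s\in[0,1]$, be a family of loops with a common base point, and let $h_t(s)$ denote parallel transport along $\gamma_t$. The standard variation formula
\begin{equation*}
h_t(1)^{-1}\partial_th_t(1)=\int_0^1\mathrm{Ad}\big(h_t(s)^{-1}\big)\hat R(\partial_s\gamma,\partial_t\gamma)\,\dd s
\end{equation*}
shows that $h_t(1)$ moves a distance at most the integral of $F$ over the region swept out. Cut $\Sigma$ along $k$ arcs to obtain a disk, and sweep out this disk once. The holonomy of its boundary is then within distance $\int_\Sigma F$ of $1$. This holonomy is a product of conjugates of the holonomy of $\partial\Omega$ and of the inverse holonomies of the $\partial\Omega_i$. Both inequalities follow by bi-invariance.
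\end{proof}

\begin{lemma}[Isoperimetric inequalities]\label{lem:iso}
For every subdisk,
\begin{equation*}
\theta^2\leq m^2+L^2\qquad\text{and}\qquad(2\pi-\theta)^2\leq(2\pi-m)^2+L^2\ .
\end{equation*}
\end{lemma}

\begin{proof}
For a real function $\phi$ with $\phi(0)=0$, the path $\tilde h:=\exp(\phi\bk)h$ starts at $1$ and satisfies
\begin{equation}\label{eq:htilde}
\tilde h'\tilde h^{-1}=(\phi'-\omega(T))\bk-\bk\times\mathrm{Rot}_\phi(ST)\ ,
\end{equation}
where $\mathrm{Rot}_\phi$ is the rotation through the angle $\phi$ about $\bk$. Let $j\in\{0,1\}$. Choose $\phi'=\omega(T)+(2\pi j-m)q/L$, replacing $q/L$ by $1/\ell$ if $L=0$. Since $\int_{\partial\Omega}\omega=m$, we have $\phi(\ell)=2\pi j$ and $\tilde h(\ell)=(-1)^jh(\ell)$. This point is at distance $|2\pi j-\theta|$ from $1$. By \eqref{eq:htilde}, the length of $\tilde h$ is $\sqrt{(2\pi j-m)^2+L^2}$.
\end{proof}

\begin{remark}\label{rem:parallel}
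If $m=2\pi$ and $j=1$, then $\phi'=\omega(T)$. In this case $\tilde h'\tilde h^{-1}=-\bk\times Z$, where $Z:=\mathrm{Rot}_\phi(ST)$ is the expression of $ST$ in a $\nabla$-parallel frame along $\partial\Omega$.
\end{remark}

\subsection{A subadditive function}
For $\theta\geq0$ and $0\leq m\leq2\pi$, write $d:=\theta-m$, $d_\pm:=\max(\pm d,0)$ and $m^*:=2\pi-m$, and define
\begin{equation*}
\Psi(\theta,m):=2d+\frac{d_+^2}{m}-\frac{d_-^2}{m^*}\ .
\end{equation*}
Here $0/0=0$, and $x/0=+\infty$ for $x>0$. The function $\Psi$ is nondecreasing in $\theta$. For $0<m<2\pi$, set $\tau:=1+d_+/m+d_-/m^*\geq1$. Then
\begin{equation}\label{eq:cases}
\begin{aligned}
&\tau=\theta/m\ ,&&\Psi=m(\tau^2-1)&&\text{if }\theta\geq m\ ,\\
&\tau=(2\pi-\theta)/m^*\ ,&&\Psi=-m^*(\tau^2-1)&&\text{if }\theta\leq m\ .
\end{aligned}
\end{equation}
In this range $\Psi$ is $C^1$, with
\begin{equation}\label{eq:dPsi}
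\partial_\theta\Psi=2\tau\qquad\text{and}\qquad\partial_m\Psi=-(1+\tau^2)\ .
\end{equation}

\begin{lemma}\label{lem:subadd}
If $m_1+m_2\leq2\pi$ and $\Psi(\theta_i,m_i)<+\infty$ for $i=1,2$, then
\begin{equation*}
\Psi(\theta_1+\theta_2,m_1+m_2)\leq\Psi(\theta_1,m_1)+\Psi(\theta_2,m_2)\ .
\end{equation*}
\end{lemma}

\begin{proof}
If $m_i=0$, then $\theta_i=0$ and there is nothing to prove. Suppose that $m_1,m_2>0$, and write $m=m_1+m_2$ and $d=d_1+d_2$. The linear term $2d$ is additive. For the other terms we use
\begin{equation}\label{eq:engel}
\frac{(x+y)^2}{s+t}\leq\frac{x^2}{s}+\frac{y^2}{t}\ .
\end{equation}
If $d_1,d_2\geq0$, the claim is \eqref{eq:engel}. If $d_1,d_2\leq0$, it follows from $d^2\geq d_1^2+d_2^2$ and $m^*\leq m_i^*$. Suppose finally that $d_1\leq0\leq d_2$, and note that $m_1^*=m^*+m_2$. If $d\leq0$, then $|d_1|=|d|+d_2$, and \eqref{eq:engel} gives $d_1^2/m_1^*\leq d^2/m^*+d_2^2/m_2$, which is the claim. If $d\geq0$, then $d_2=d+|d_1|$ and
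\begin{equation*}
\frac{d^2}{m}+\frac{d_1^2}{m_1^*}\leq\frac{d^2+d_1^2}{m_2}\leq\frac{d_2^2}{m_2}\ ,
\end{equation*}
which is again the claim.
\end{proof}

For a subdisk $\Omega$, we write $\Psi(\Omega):=\Psi(\theta(\Omega),m(\Omega))$.

\begin{lemma}\label{lem:Psi}
\leavevmode
\begin{enumerate}
\item In the situation of Lemma \ref{lem:Stokes}, $\Psi(\Omega)\leq\sum_i\Psi(\Omega_i)+\int_\Sigma b$.
\item If $0<m(\Omega)<2\pi$, then $|\Psi(\Omega)|\leq\sqrt{\tau^2-1}\,L(\Omega)$.
\item If $m(\Omega)=0$, or if $m(\Omega)=2\pi$ and $\Omega$ is interior, then $\Psi(\Omega)=0$.
\end{enumerate}
In particular, $\Psi$ is finite on interior subdisks.
\end{lemma}

\begin{proof}
Let $\rho:=\int_\Sigma F$, $\mu:=\int_\Sigma|\sigma|$ and $\beta:=\int_\Sigma b$. By Lemma \ref{lem:F} and the Cauchy--Schwarz inequality, $\rho^2\leq\mu(\mu+\beta)$. Hence $\Psi(\rho,\mu)\leq\beta$, since $\Psi(\rho,\mu)$ is nonpositive if $\rho\leq\mu$, and equals $(\rho^2-\mu^2)/\mu$ otherwise. Together with Lemma \ref{lem:Stokes}, this proves (1) for $k=0$. In particular, $\Psi<+\infty$ on all subdisks, and the general case of (1) follows from Lemmas \ref{lem:Stokes} and \ref{lem:subadd}.

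By \eqref{eq:cases}, Lemma \ref{lem:iso} says that $L^2\geq m^2(\tau^2-1)$ if $\theta\geq m$, and that $L^2\geq(m^*)^2(\tau^2-1)$ if $\theta\leq m$. This gives (2).

In both cases of (3), $\sigma$ vanishes on one side of $\partial\Omega$. Thus $L=0$, and Lemma \ref{lem:iso} gives $\theta=m$.
\end{proof}

\subsection{A lower bound for the second variation}
We come to the main estimate.

\begin{proposition}\label{prop:main}
Let $\Omega$ be a subdisk with $\Psi(\Omega)>-\infty$. If $u\in C^\infty(\Omega)$ equals a constant $t$ on $\partial\Omega$, then
\begin{equation*}
I_\Omega(u\nu)\geq t^2\,\Psi(\Omega)\ .
\end{equation*}
\end{proposition}

\begin{proof}
By approximation in $W^{1,2}$, with the boundary value fixed, we may suppose that $u$ is a Morse function with distinct critical values and with no critical point on $\partial\Omega$. For a subdisk $\Omega'\subseteq\Omega$ on whose boundary $u$ is constant, set
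\begin{equation*}
W(\Omega'):=(u|_{\partial\Omega'})^2\,\Psi(\Omega')\ .
\end{equation*}
By Lemma \ref{lem:Psi}(1), $\Psi(\Omega)-\int_\Omega b\leq\Psi(\Omega')\leq\int_\Omega b$. Thus $\Psi(\Omega')$ is bounded independently of $\Omega'$.

For each critical point $p$ and small $\epsilon>0$, let $\Sigma_p$ be the component of $\{|u-u(p)|\leq\epsilon\}$ containing $p$. It is a disk or a pair of pants, and its area tends to $0$ with $\epsilon$. The rest of $\Omega$ consists of annuli foliated by regular level circles. Each piece $\Sigma$ of this decomposition is a subdisk $\Omega'$ with at most two subdisks $\Omega_i'$ removed. We claim that
\begin{equation}\label{eq:piece}
W(\Omega')-\sum_iW(\Omega_i')\leq I_\Sigma(u\nu)+o(1)\qquad\text{as }\epsilon\to0\ .
\end{equation}
The number of pieces does not depend on $\epsilon$, and the sum of the left-hand sides telescopes to $W(\Omega)$. The proposition therefore follows from \eqref{eq:piece}.

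\medskip
\noindent\emph{Critical pieces:} On $\Sigma_p$, $u^2=u(p)^2+O(\epsilon)$. By Lemma \ref{lem:Psi}(1) and the boundedness of $\Psi$, the left-hand side of \eqref{eq:piece} is at most $u(p)^2\int_{\Sigma_p}b+O(\epsilon)=o(1)$. Since also $I_{\Sigma_p}(u\nu)=o(1)$, \eqref{eq:piece} holds.

\medskip
\noindent\emph{Annuli:} Here we prove \eqref{eq:piece} with no error term. Replacing $u$ by $-u$ if necessary, the level circles bound an increasing family of subdisks $\Omega_s$ with $u=s$ on $\partial\Omega_s$. Write $\psi(s):=\Psi(\Omega_s)$ and, for a function $v$, write $[v]:=\int_{\partial\Omega_s}v/|\nabla u|$. By the coarea formula and Lemma \ref{lem:Stokes}, $m$ and $\theta$ are Lipschitz in $s$, and almost everywhere
\begin{equation*}
m'=[a+q^2]\qquad\text{and}\qquad|\theta'|\leq[F]\ .
\end{equation*}
On the interval where $0<m<2\pi$, the function $\psi$ is locally Lipschitz. By \eqref{eq:dPsi} and \eqref{eq:F},
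\begin{equation*}
\psi'\leq2\tau[F]-(1+\tau^2)[a+q^2]\leq[b]-(1+\tau^2)[q^2]\ .
\end{equation*}
By Lemma \ref{lem:Psi}(2) and Young's inequality,
\begin{equation*}
2s\psi\leq\int_{\partial\Omega_s}2|s|\sqrt{\tau^2-1}\,q\leq\big[|\nabla u|^2\big]+s^2(\tau^2-1)[q^2]\ .
\end{equation*}
The terms involving $\tau$ cancel, and we obtain
\begin{equation*}
(s^2\psi)'\leq\big[|\nabla u|^2+(b-2q^2)u^2\big]=\frac{\dd}{\dd s}I_{\Omega_s}(u\nu)\ .
\end{equation*}
On the intervals where $m=0$ or $m=2\pi$, both $\psi$ and $q$ vanish, and the same inequality is trivial. Finally, Lemma \ref{lem:Psi}(1) gives $\psi(s')-\psi(s)\leq C(s'-s)$ for $s<s'$, so $\psi$ can only jump downwards at the ends of these intervals. Hence $I_{\Omega_s}(u\nu)-s^2\psi(s)$ is nondecreasing, which proves \eqref{eq:piece}.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}

By \eqref{eq:GB}, we have $\int_D|\sigma|\leq2\pi$ in all cases of the theorem. A normal field may have zeros, so it need not be of the form $u\nu$. To deal with this, we view $D$ as a minimal disk in $M\times\R$, which is again nonpositively curved. Let $\be$ be the unit vector field of the second factor. For a normal field $V$ of $D$ in $M$ and a function $\chi$,
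\begin{equation}\label{eq:split}
I_\Omega(V+\chi\be)=I_\Omega(V)+\int_\Omega|\nabla\chi|^2\ .
\end{equation}
Let $\rho$ be a smooth function which is positive in the interior of $D$ and equals the distance to $\partial D$ near $\partial D$. Every smooth normal field $V$ vanishing on $\partial D$ can be written $V=\rho U$ with $U$ smooth. For $\epsilon>0$, set
\begin{equation*}
w:=\sqrt{|U|^2+\epsilon^2}\qquad\text{and}\qquad\nu_\epsilon:=\frac{U+\epsilon\be}{w}\ .
\end{equation*}
A subscript $\epsilon$ will indicate quantities associated with the unit normal field $\nu_\epsilon$.

\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
Apply Proposition \ref{prop:main}, with $t=0$, to interior subdisks. It gives $I_D(u\nu_\epsilon)\geq0$ for all $u$ compactly supported in the interior, and hence for all $u$ vanishing on $\partial D$. For $u=\rho w$ this reads $I_D(V)+\epsilon^2\int_D|\nabla\rho|^2\geq0$. Now let $\epsilon\to0$.
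\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Suppose that $\lambda_0(J)=0$, and let $V=\rho U\not\equiv0$ solve $JV=0$. We must show that $\int_D|\sigma|=2\pi$ and that $K_{\partial D}>4\pi$. The open set
\begin{equation*}
G:=\{x\in\partial D\ |\ U(x)\neq0\}
\end{equation*}
is dense in $\partial D$. Indeed, if $U$ vanished on an arc, the extension of $V$ by zero across this arc would satisfy $|\Delta V|\leq C(|V|+|\nabla V|)$, contradicting unique continuation \cite{Aro57}.

\medskip
\noindent\emph{Step 1: an inequality on the boundary.} Fix $\epsilon$. For small $t>0$, $\Omega_t:=\{\rho w\geq t\}$ is an interior subdisk. The normal field $V_t:=V+(t\epsilon/w)\be$ vanishes nowhere and equals $t\nu_\epsilon$ on $\partial\Omega_t$. Apply Proposition \ref{prop:main} to $\Omega_t$, the unit field $V_t/|V_t|$ and the function $|V_t|$. Since $\Psi$ only depends on the unit field along the boundary, \eqref{eq:split} and integration by parts give
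\begin{equation}\label{eq:blowup}
t^2\Psi_\epsilon(\Omega_t)\leq I_{\Omega_t}(V)+O(t^2)=-t\int_{\partial D}\frac{|U|^2}{w}+O(t^2)\ .
\end{equation}
Thus $\Psi_\epsilon(\Omega_t)\to-\infty$ as $t\to0$, and $\Psi_\epsilon(D)=-\infty$ by Lemma \ref{lem:Psi}(1). This means that
\begin{equation*}
\int_D|\sigma|=2\pi\qquad\text{and}\qquad\theta_\epsilon(D)<2\pi\ ,
\end{equation*}
which proves the first assertion. Lemma \ref{lem:iso} now gives $L_\epsilon(D)>0$, so $\sigma\not\equiv0$ on $\partial D$.

By \eqref{eq:cases}, $-\Psi_\epsilon(\Omega_t)\leq(2\pi-\theta_\epsilon(\Omega_t))^2/m^*(\Omega_t)$ for small $t$. Moreover $m^*(\Omega_t)/t$ tends to $\int_{\partial D}|\sigma|/w$. Letting $t\to0$ in \eqref{eq:blowup}, we obtain
\begin{equation}\label{eq:bdry}
\int_{\partial D}\frac{|U|^2}{w}\cdot\int_{\partial D}\frac{|\sigma|}{w}\leq\big(2\pi-\theta_\epsilon(D)\big)^2\ .
\end{equation}

\medskip
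\noindent\emph{Step 2: the case of equality.} Let $\epsilon\to0$. On $\partial D$, $S_\epsilon$ converges pointwise and boundedly to a limit $S_0$, which is the shape operator of $U/|U|$ on $G$ and is zero elsewhere. Its norm $q_0:=|S_0T|$ satisfies $q_0^2\leq|\sigma|$. The paths $\tilde h_\epsilon$ of Remark \ref{rem:parallel} converge uniformly to a Lipschitz path $\tilde h_0$. It satisfies $\tilde h_0'\tilde h_0^{-1}=-\bk\times Z_0$, where $Z_0$ is the expression of $S_0T$ in a parallel frame. The endpoints of $\tilde h_0$ are at distance $\delta:=\lim_{\epsilon\to0}(2\pi-\theta_\epsilon(D))$, and its length is $\int_{\partial D}q_0$. By \eqref{eq:bdry}, monotone convergence and the Cauchy--Schwarz inequality, with all integrals taken over $\partial D$ and $0/0=0$,
\begin{equation*}
0<\int|U|\int\frac{|\sigma|}{|U|}\leq\delta^2\leq\Big(\int q_0\Big)^2\leq\int|U|\int\frac{q_0^2}{|U|}\leq\int|U|\int\frac{|\sigma|}{|U|}\ .
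\end{equation*}
Equality therefore holds in all the weak inequalities. It follows, first, that $q_0$ is a positive multiple of $|U|$. It follows, second, that $\tilde h_0$ moves monotonically along a geodesic through $1$, that is, along a one-parameter subgroup. Hence $Z_0/q_0$ is constant on $G$. In other words, the unit field $S_0T/q_0$ is parallel along $G$.

Suppose now that $K_{\partial D}\leq4\pi$. By \eqref{eq:GB}, $\int_{\partial D}k_D=4\pi$ and $A(T,T)\equiv0$. Then $S_0T$ is orthogonal to $T$, so $T$ is also parallel along $G$. Since $G$ is dense, $k_D\equiv0$. This contradicts $\int_{\partial D}k_D=4\pi$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}

Let $M$ and $c$ be as in Theorem \ref{thm:A}. Like Nitsche, we deduce uniqueness from the mountain pass principle of Morse--Tompkins \cite{MT39} and Shiffman \cite{Shi39}. For Riemannian versions of this principle, see \cite{JS90,LSZ20}. As we need a version which allows $M$ to have a boundary and keeps the parametrizations monotone, we give a full proof. The idea of combining the continuity of area on harmonic maps with conformal reparametrization is classical; see \cite[Chapter VI]{Cou50}.

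\subsection{Minimal disks are strict local minima}

\begin{lemma}\label{lem:nobranch}
Every branched minimal disk $u$ bounded by $c$ is an immersion of $\cD$, and is strictly stable.
\end{lemma}

\begin{proof}
Suppose that $z_0$ is a branch point. By \eqref{eq:GBbranched}, it is the only one, $\sigma\equiv0$, and $k_D=|\on_TT|\geq0$. By \eqref{eq:Gauss}, $u$ is totally geodesic. The induced metric is thus flat, with locally convex boundary, and has a cone point at $z_0$. The cone angle is $4\pi$ if $z_0\in\D$, and $3\pi$ otherwise. Let $\delta:\cD\to\mathbb{C}$ be its developing map, which is holomorphic in $\D$, normalized by $\delta(z_0)=0$.

By convexity, every shortest path from $z_0$ is a geodesic. It is sent by $\delta$ to a straight segment, and by $u$ to a geodesic of $\hat M$. Comparing initial velocities, we find that $u=\exp_{u(z_0)}\circ\,\iota\circ\delta$, where $\iota$ is a linear isometry from $\mathbb{C}$ onto the limiting tangent plane of $u$ at $z_0$. Since $u$ is injective on $\partial\D$, so is $\delta$. By the argument principle, $\delta$ is then injective on $\D$. This is impossible near a cone point of angle greater than $2\pi$.

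Thus $u$ is an immersion, and it is strictly stable by Theorem \ref{thm:B}.
\end{proof}

The next lemma is a parametric form of a theorem of White \cite{Whi94}. The comparison of second variations in its proof is as in \cite{EM08}.

\begin{lemma}\label{lem:localmin}
Let $v$ be a branched minimal disk bounded by $c$. Let $u:\cD\to M$ be continuous and of finite energy, with $u(\partial\D)\subseteq c$. If $u$ is sufficiently close to $v$ in the uniform norm, then $E(u)\geq E(v)$, with equality only if $u=v\circ w$ for some $w\in\Aut(\D)$.
\end{lemma}

\begin{proof}
Let $\Exp$ be the exponential map of an auxiliary metric on $\hat M$ for which $c$ is a geodesic. Let $\mathcal{H}$ be the space of $W^{1,2}$ sections of $v^*T\hat M$ which are tangent to $c$ along $\partial\D$. Then $u=\Exp_v(X)$ for a uniformly small, continuous $X\in\mathcal{H}$. The energy density of $u$ is a quadratic polynomial in $\on X$, with coefficients depending smoothly on $(z,X)$. Since $v$ is harmonic and conformal, the first variation vanishes on $\mathcal{H}$. Hence
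\begin{equation}\label{eq:Taylor}
E(\Exp_vX)=E(v)+\tfrac12Q(X)+O\big(\|X\|_{C^0}\|X\|_{W^{1,2}}^2\big)\ ,
\end{equation}
where $Q(X)$ is the sum of $\int|\on X|^2$ and a weakly continuous quadratic form on $\mathcal{H}$.

If $s_1\geq s_2$ are the singular values of $\dd u$, then $E(u)-\Area(u)=\frac12\int_\D(s_1-s_2)^2$. For smooth $X$, differentiating this identity twice along $\Exp_v(tX)$ gives
\begin{equation*}
Q(X)=I_D(X^\perp)+\frac12\int_D\|\dot g^\circ\|^2\ .
\end{equation*}
Here $D$ is the immersed disk $v$, and $\dot g^\circ$ is the trace-free part of the first variation of the induced metric. By density, this holds on all of $\mathcal{H}$. By Lemma \ref{lem:nobranch}, $Q\geq0$, and $Q(X)=0$ only if $X=\dd v(Y)$ for a holomorphic vector field $Y$ tangent to $\partial\D$. The kernel of $Q$ is therefore the $3$-dimensional space $\mathcal{K}:=\dd v(\mathfrak{aut}(\D))$. By the form of $Q$, there is $\epsilon>0$ such that $Q(X)\geq\epsilon\|X\|^2_{W^{1,2}}$ on the $L^2$-orthogonal complement of $\mathcal{K}$.

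On a small closed ball about the identity in $\Aut(\D)$, consider the map sending $w$ to the $L^2$-projection of $\Exp_v^{-1}(u\circ w)$ onto $\mathcal{K}$. For $u=v$, this is a diffeomorphism onto a neighbourhood of $0$. For $u$ uniformly close to $v$, it therefore has a zero, by degree theory. Since $E(u\circ w)=E(u)$, we may thus suppose that $X$ is orthogonal to $\mathcal{K}$. The result now follows from \eqref{eq:Taylor}.
\end{proof}

\subsection{A compact space of harmonic maps}
By \cite{ABB93}, a Riemannian manifold with boundary is locally CAT$(0)$ if $\sect\leq0$ and the intrinsic curvature of $\partial M$ is nonpositive on each $2$-plane on which its second fundamental form $\mathrm{II}$ is negative semidefinite. By two-convexity, $\mathrm{II}$ has nonnegative trace on every $2$-plane. It thus vanishes on the planes in question, and the condition holds by Gauss' equation. Being complete and simply connected, $M$ is therefore a CAT$(0)$ space \cite[Theorem II.4.1]{BH99}.

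The following results of Korevaar--Schoen \cite[\S\S2.2, 2.4]{KS93} then apply to maps from $\D$ to $M$.
\begin{itemize}
\item The energy is convex along geodesic homotopies, and for each map of finite energy there is a unique energy \emph{minimizer} with the same trace.
\item Minimizers are locally Lipschitz, with constants depending only on the energy and on the distance to $\partial\D$.
\item If $u$ and $u'$ are minimizers, then $\dist(u,u')^2$ is subharmonic.
\end{itemize}
By the last property, with $u'$ constant, a minimizer with continuous trace is continuous on $\cD$. The distance between two such minimizers is greatest on $\partial\D$.

Fix a parametrization $c:\partial\D\to M$. Let $\X$ be the set of minimizers with trace $c\circ\varphi$, where $\varphi$ is a continuous, weakly monotone self-map of $\partial\D$ of degree one fixing $1$, $i$ and $-1$. This set is nonempty, as $M$ is simply connected. We give it the uniform topology, and we set
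\begin{equation*}
\X_\Lambda:=\{u\in\X\ |\ E(u)\leq\Lambda\}\ .
\end{equation*}
All elements of $\X$ take values in a fixed compact ball of $M$. We embed a neighbourhood of this ball in $\hat M$ isometrically in some $\R^N$.

\begin{lemma}\label{lem:compact}
There is $C>0$ such that, for all $u\in\X$ and all $\phi\in(W^{1,2}_0\cap L^\infty)(\D,\R^N)$,
\begin{equation}\label{eq:weak}
\Big|\int_\D\langle\dd u,\dd\phi\rangle\Big|\leq C\int_\D|\phi|\,|\dd u|^2\ .
\end{equation}
Each $\X_\Lambda$ is compact, and its convergent sequences converge in $C^1_{\mathrm{loc}}(\D)$.
\end{lemma}

\begin{proof}
Near the ball, let $\Pi$ be the nearest point projection onto $\hat M$, followed by the retraction onto $M$ along geodesics normal to $\partial M$. Its local Lipschitz constant at $y$ is at most $1+C\,\dist(y,M)$. Thus, for small $|t|$,
\begin{equation*}
E(u)\leq E\big(\Pi(u+t\phi)\big)\leq\frac12\int_\D(1+C|t\phi|)^2\,|\dd u+t\,\dd\phi|^2\ ,
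\end{equation*}
and \eqref{eq:weak} follows as $t\to0^\pm$. Hence $|\Delta u|\leq C|\dd u|^2$. By the local Lipschitz bound, $\X_\Lambda$ is bounded in $W^{2,p}_{\mathrm{loc}}$ for all $p<\infty$, which gives the last assertion.

By the Courant--Lebesgue lemma \cite{Cou50}, the traces of elements of $\X_\Lambda$ are equicontinuous. Uniform convergence of traces implies uniform convergence of minimizers, and $E$ is lower semicontinuous. Hence $\X_\Lambda$ is compact.
\end{proof}

\begin{lemma}\label{lem:conformal}
Every weakly conformal element of $\X$ is a branched minimal disk. Conversely, every branched minimal disk bounded by $c$ is represented by an element of $\X$.
\end{lemma}

\begin{proof}
Let $u\in\X$ be weakly conformal, and let $\mathbf{t}\in L^\infty_{\mathrm{loc}}$ be its tension field as a map to $\hat M$. Let $\varrho$ be the signed distance to $\partial M$, positive inside $M$. We may vary $u$ along vector fields which point weakly inwards along $\partial M$. This shows that, almost everywhere, $\mathbf{t}=0$ outside the set $\{u\in\partial M\}$, and $\mathbf{t}=-\lambda\on\varrho$ with $\lambda\geq0$ on this set. The first and second derivatives of $\varrho\circ u\in W^{2,p}_{\mathrm{loc}}$ vanish almost everywhere on this set. There, $u_x$ and $u_y$ are tangent to $\partial M$, and
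\begin{equation*}
0=\Delta(\varrho\circ u)=-\lambda-\mathrm{II}(u_x,u_x)-\mathrm{II}(u_y,u_y)\ .
\end{equation*}
By conformality and two-convexity, $\mathrm{II}(u_x,u_x)+\mathrm{II}(u_y,u_y)\geq0$. Hence $\lambda=0$, so $u$ is harmonic and therefore smooth.

Conversely, let $v$ be a branched minimal disk, normalized at $1$, $i$ and $-1$. Let $u$ be the minimizer with the same trace, and let $u_s$ be the geodesic homotopy from $v$ to $u$. For small $s>0$, Lemma \ref{lem:localmin} gives $E(v)\leq E(u_s)\leq(1-s)E(v)+sE(u)$. Thus $E(v)\leq E(u)$, and $v=u\in\X$.
\end{proof}

\begin{lemma}\label{lem:area}
The area is continuous on $\X_\Lambda$.
\end{lemma}

\begin{proof}
Let $u_k\to u$ in $\X_\Lambda$, and let $N_r:=\{1-r<|z|<1\}$. By Lemma \ref{lem:compact}, it suffices to show that $\limsup_k\Area(u_k|_{N_{r/2}})$ tends to $0$ with $r$.

Let $\pi_c$ be the nearest point projection onto $c$ in $\R^N$, and let $\delta_k:=|u_k-\pi_cu_k|$. These are defined on $N_r$ for small $r$ and large $k$. Let $s_1\geq s_2$ be the singular values of $\dd u_k$. At a point $y$, $\dd\pi_c$ is $1+O(\dist(y,c))$ times the orthogonal projection onto a line, so
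\begin{equation*}
\langle\dd u_k,\dd(u_k-\pi_cu_k)\rangle\geq s_2^2-C\delta_k|\dd u_k|^2\ .
\end{equation*}
Apply \eqref{eq:weak} to $\phi=\chi\,(u_k-\pi_cu_k)$, where $\chi(z):=\max\big(0,1-(1-|z|)/r\big)$. This field vanishes on $\partial\D$, and we obtain
\begin{equation*}
\frac12\int_{N_{r/2}}s_2^2\leq C\Lambda\sup_{N_r}\delta_k+\frac{\sqrt{2\Lambda}}{r}\,\|\delta_k\|_{L^2(N_r)}\ .
\end{equation*}
As $k\to\infty$, $\delta_k$ converges uniformly to $\delta:=\dist(u,c)$. Since $\delta$ vanishes on $\partial\D$, Poincar\'e's inequality gives $\|\delta\|_{L^2(N_r)}\leq Cr\|\dd u\|_{L^2(N_r)}$. The limit of the right-hand side therefore tends to $0$ with $r$. This suffices, because
\begin{equation*}
\Area(u_k|_{N_{r/2}})=\int_{N_{r/2}}s_1s_2\leq\sqrt{2\Lambda}\,\|s_2\|_{L^2(N_{r/2})}\ .\qedhere
\end{equation*}
\end{proof}

\subsection{The mountain pass}

\begin{lemma}\label{lem:T}
There is a map $\T:\X\to\X$ which is continuous on each $\X_\Lambda$, fixes the weakly conformal elements, and satisfies
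\begin{equation}\label{eq:T}
E(\T u)\leq E(u)-\frac{\big(E(u)-\Area(u)\big)^3}{\big(\pi+4E(u)\big)^2}\ .
\end{equation}
\end{lemma}

\begin{proof}
For $u\in\X$, let $s_1\geq s_2$ be the singular values of $\dd u$. The metric
\begin{equation*}
g_u:=u^*\og+(1+|\dd u|^2)|\dd z|^2
\end{equation*}
has dilatation $B$ with respect to $|\dd z|^2$, where
\begin{equation*}
B^2=\frac{1+2s_1^2+s_2^2}{1+s_1^2+2s_2^2}\in[1,2]\ .
\end{equation*}
By \cite{AB60}, there is a unique quasiconformal homeomorphism $w_u$ of $\cD$ which fixes $1$, $i$ and $-1$ and is conformal from $g_u$ to $|\dd z|^2$. Moreover, such homeomorphisms converge uniformly when their Beltrami coefficients converge almost everywhere with uniformly bounded dilatation. Define $\T u$ to be the minimizer with the same trace as $u\circ w_u^{-1}$. By Lemma \ref{lem:compact}, $\T$ is continuous on $\X_\Lambda$. If $u$ is weakly conformal, then $w_u$ is the identity and $\T u=u$.

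We have $E(\T u)\leq E(u\circ w_u^{-1})=\frac12\int_\D(s_1^2/B+Bs_2^2)$. Write $x:=s_1^2-s_2^2$ and $y:=1+2|\dd u|^2$. Since $B^2s_2^2\leq s_1^2$ and $1-B^{-1}\geq\frac12(1-B^{-2})\geq x/(2y)$,
\begin{equation*}
E(u)-E(\T u)\geq\frac12\int_\D s_1^2(1-B^{-1})^2\geq\frac18\int_\D\frac{x^3}{y^2}\geq\frac{(\int_\D x)^3}{8(\int_\D y)^2}\ ,
\end{equation*}
by H\"older's inequality. Finally, $\int_\D y=\pi+4E(u)$ and $\int_\D x\geq\int_\D(s_1-s_2)^2=2(E(u)-\Area(u))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:compact}, $E$ attains its minimum on $\X$. By \eqref{eq:T}, a minimum point satisfies $E=\Area$. It is thus weakly conformal, and it is a branched minimal disk by Lemma \ref{lem:conformal}. In view of Lemma \ref{lem:nobranch}, only uniqueness remains to be proved.

Suppose that $v_0\neq v_1$ are branched minimal disks in $\X$, with traces $c\circ\varphi_0$ and $c\circ\varphi_1$. Interpolating linearly between the lifts of $\varphi_0$ and $\varphi_1$ to $\R$ gives a path of uniformly Lipschitz traces. The corresponding minimizers form a path in some $\X_\Lambda$. Let $\Lambda_*$ be the infimum of those $\Lambda$ for which $v_0$ and $v_1$ lie in the same connected component $\mathcal{C}_\Lambda$ of $\X_\Lambda$. As a nested intersection of compact connected sets,
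\begin{equation*}
\mathcal{C}:=\bigcap_{\Lambda>\Lambda_*}\mathcal{C}_\Lambda\subseteq\X_{\Lambda_*}
\end{equation*}
is compact and connected, and it contains $v_0$ and $v_1$.

The set $\T(\mathcal{C})$ is also connected and contains $v_0$ and $v_1$. By the definition of $\Lambda_*$, there are therefore $u_k\in\mathcal{C}$ with $E(\T u_k)\to\Lambda_*$. By \eqref{eq:T}, $E(u_k)\to\Lambda_*$ and $\Area(u_k)\to\Lambda_*$. A subsequence converges to some $v\in\mathcal{C}$, and by Lemma \ref{lem:area},
\begin{equation*}
\Lambda_*=\Area(v)\leq E(v)\leq\Lambda_*\ .
\end{equation*}
Thus $v$ is weakly conformal, and hence is a branched minimal disk of energy $\Lambda_*$. By Lemma \ref{lem:localmin} and the normalization at three points, $v$ is isolated in $\X_{\Lambda_*}$. This is impossible, because $\mathcal{C}$ is connected and has more than one point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ball}]
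We use the following theorem of Meeks--Yau \cite{MY82}, as well as their barrier argument. Let $N$ be a compact $3$-manifold whose boundary is piecewise smooth, with mean convex faces meeting at interior angles less than $\pi$. Then every smooth Jordan curve in $\partial N$ which is null-homotopic in $N$ bounds an embedded minimal disk of least area among disks in $N$.

Taking $N=\ball$, we see that the unique disk $D$ given by Theorem \ref{thm:A} is embedded. Let $\Sigma$ be a compact, connected, embedded minimal surface with boundary $c$. If $\Sigma\subseteq\mathbb{S}^2$, it is a disk, so $\Sigma=D$. Otherwise, by the maximum principle and Hopf's lemma, $\Sigma$ meets $\mathbb{S}^2$ only along $c$, and does so transversally. It thus divides $\ball$ into two regions $N_\pm$ of the above type. Each contains a component of $\mathbb{S}^2\setminus c$, and hence contains a minimal disk bounded by $c$. By uniqueness, $D\subseteq N_+\cap N_-=\Sigma$, so that $\Sigma=D$.
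\end{proof}

\section{Proof of Theorem \ref{thm:C}}

Fix $h>\pi/2$ such that $2\pi+4h<4\pi+\epsilon$. For $\lambda>0$, consider the piece of helicoid
\begin{equation*}
D_\lambda:=\big\{(re^{i\vartheta},\lambda\vartheta)\ \big|\ r,\vartheta\in\R\ ,\ r^2+\vartheta^2/h^2\leq1\big\}\subseteq\mathbb{C}\times\R\ .
\end{equation*}
It is a minimal disk, properly embedded in the solid ellipsoid $B_\lambda:=\{|\zeta|^2+z^2/(\lambda h)^2\leq1\}$. Let $c_\lambda\subseteq\partial B_\lambda$ be its boundary.

\medskip
\noindent\emph{Total curvature:} As $\lambda\to0$, $c_\lambda$ converges smoothly to the plane curve $\zeta(t)=\cos t\,e^{ih\sin t}$. With $s=\sin t$,
\begin{equation*}
\zeta'(t)=\big(-s+ih(1-s^2)\big)e^{ihs}\neq0\ .
\end{equation*}
The argument of $\zeta'$ increases from $-h$ to $\pi+h$ as $s$ goes from $-1$ to $1$. Hence $K_{c_\lambda}\to2\pi+4h$.

\medskip
\noindent\emph{Instability:} In the conformal coordinates $(x,\vartheta)$ given by $r=\lambda\sinh x$, the second variation of area is
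\begin{equation*}
\int\big(u_x^2+u_\vartheta^2-2u^2\cosh^{-2}x\big)\,\dd x\,\dd\vartheta\ .
\end{equation*}
On the strip $\{|\vartheta|<h\}$, the function $\cos(\pi\vartheta/2h)/\cosh x$ is a Dirichlet eigenfunction of this form, with eigenvalue $(\pi/2h)^2-1<0$. As $\lambda\to0$, the parameter domains of $D_\lambda$ exhaust this strip. We may therefore fix $\lambda$ so small that $D_\lambda$ is unstable and $K_{c_\lambda}<4\pi+\epsilon$.

\medskip
\noindent\emph{Passage to hyperbolic space:} In cylindrical coordinates, the metrics
\begin{equation*}
\og_\kappa:=\dd\rho^2+\kappa^{-2}\sinh^2(\kappa\rho)\,\dd\varphi^2+\cosh^2(\kappa\rho)\,\dd z^2
\end{equation*}
are complete, have constant curvature $-\kappa^2$, and converge smoothly to the Euclidean metric $\og_0$ as $\kappa\to0$. The half-turn about any ruling of the helicoid is an isometry of $\og_\kappa$ which preserves the helicoid and reverses its normal along that ruling. Hence $D_\lambda$ is minimal for every $\og_\kappa$.

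For small $\kappa\geq0$, $B_\lambda$ is still strictly convex, $D_\lambda$ is still unstable, and $K_{c_\lambda}<4\pi+\epsilon$. By \eqref{eq:GB}, $\int_{D_\lambda}|\sigma|<2\pi+\epsilon$. By the Meeks--Yau theorem, $c_\lambda$ also bounds an embedded least area disk in $B_\lambda$, which cannot be $D_\lambda$. Taking $\kappa=0$ gives the example in $\R^3$. Taking $\kappa>0$ and rescaling gives the example in $\mathbb{H}^3$. \qed

\end{document}
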